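\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Fl}{Fl}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}

\title{Miura products of $W$-algebra modules and cluster algebras}
\author{Claude}
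\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantum Miura transformation defines a product on the modules over the principal $W$-algebras of $\mathfrak{gl}_n$, $n\geq 0$. It is the $W$-algebra counterpart of Feigin--Frenkel parabolic induction. For every negative rational shifted level $-p/q$ we prove that the simple modules of integral highest weight multiply as elements of the dual canonical basis of type $A^{(1)}_{p+q-1}$, and that the product of a real simple module with any simple module has a simple head and a simple socle. Consequently these modules give monoidal categorifications of the cluster algebras of unipotent cells. As an application we obtain short exact sequences relating the $W$-algebras of three consecutive ranks.
\end{abstract}

\maketitle

\section{Introduction}
Feigin and Frenkel \cite{FeiFre90} attached to every parabolic subalgebra of a simple Lie algebra an induction functor for the corresponding affine Kac--Moody algebras. For the Borel subalgebra it produces the Wakimoto modules. Arakawa \cite{Ara14} resolved admissible representations by these modules, as conjectured in \cite{FKW92}, and used the parabolic functors to compare admissible representations of different ranks. This leads to a basic question: what does the induction do to an \emph{arbitrary} simple module?

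We study this question for the principal $W$-algebras $\W_n$ of $\mathfrak{gl}_n$. Here the induction is the restriction along the embedding $\W_{m+n}\subset \W_m\otimes\W_n$ given by the Miura transformation, see \cite{FatLuk88,Gen20}. It gives an associative product $M\times N$, which we call the \emph{Miura product}. The Fock modules over $\W_n$ are the $n$-fold products of simple $\W_1$-modules. For $n=2$ their structure was found by Feigin and Fuchs \cite{FeiFuc90}. For general $n$ the irreducible characters are known \cite{Ara07}, and so is an $R$-matrix between Fock modules with generic parameters \cite{MauOko19}. We are not aware of a structure theory for products of arbitrary simple modules.

In this paper we give such a theory when the shifted level is
\begin{align*}
 \kappa=k+n=-p/q,\qquad p,q\in\Z_{>0},\quad (p,q)=1.
\end{align*}
For the Virasoro algebra these are the central charges $13+6(p/q+q/p)$. Let $\Cat$ be the category of finite length modules with integral highest weights, summed over all $n$. A simple module $M$ is called \emph{real} if $M\times M$ is simple. We prove the following.
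\begin{enumerate}
\item If $M,N\in\Cat$ are simple and one of them is real, then $M\times N$ has a simple head and a simple socle. They are the images of renormalized $R$-matrices (Theorem \ref{Th:head}).
\item The simple objects of $\Cat$ multiply as elements of the dual canonical basis of type $A^{(1)}_{p+q-1}$ (Theorem \ref{Th:canonical}). This determines the composition factors of all their products. The Kac--Moody type is dictated by the level and does not depend on the ranks.
\item Subcategories exhausting $\Cat$ are monoidal categorifications of the cluster algebras of unipotent cells. All cluster monomials are classes of real simple modules, and all exchange relations come from non-split short exact sequences (Theorem \ref{Th:cluster}).
\end{enumerate}

We indicate the main steps. The Kazhdan--Lusztig multiplicities for $\W_n$, known by \cite{Ara07,KasTan00}, can be read off from the stack of vector bundles on the weighted projective line $\mathbb{P}(p,q)$. In this form they make sense for all ranks at once, and the product of Fock modules corresponds to the direct sum of bundles. A tilting bundle then leads to Lusztig's perverse sheaves on an affine quiver, which gives (2). The proof of (1) follows the strategy of Kang, Kashiwara, Kim and Oh \cite{KKKO15} for quantum affine and quiver Hecke algebras. However, we have neither dual objects nor a functorial $R$-matrix at our disposal. We replace both by arguments resting on the fact that the Miura operator is a monic differential operator (Lemma \ref{Lem:triple} and Proposition \ref{Pro:generic}). Statement (3) follows from (1), (2) and the theorem that cluster monomials are dual canonical \cite{KKKO18}.

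As an application, let $V_n(a)$ be the vacuum module $\W_n$ with its Heisenberg zero mode shifted, as in \S\ref{subsection:T}. We obtain non-split exact sequences of $\W_{2n}$-modules
\begin{multline*}
 0\to V_{n+1}(a)\times V_{n-1}(a+p+q)\to V_n(a)\times V_n(a+p+q)\\
 \to V_n(a+p)\times V_n(a+q)\to 0
\end{multline*}
whose outer terms are simple (Theorem \ref{Th:T-system}).

Monoidal categorification was introduced by Hernandez and Leclerc \cite{HerLec10}. The cluster algebras in (3) were categorified by quiver Hecke algebras in \cite{KKKO18}, and for $p=q=1$ they also occur in the coherent Satake category \cite{CauWil19}. What is new here is their realization by $W$-algebra modules. Nearby work includes the $R$-matrices for shifted Yangians \cite{HerZha24} and a recent preprint on cluster structures for finite-type modules over quantum toroidal $\mathfrak{gl}_1$ \cite{Tor26}; we do not use it and have not compared it with our setting. We stress two limits of our results. They do not cover positive $\kappa$, where the minimal series live and Fock modules can have infinite length. Moreover, we do not claim an equivalence between $\Cat$ and a category of quiver Hecke modules.

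The Miura product is defined in \S\ref{section:product}. In \S\ref{section:bundles} we express the multiplicities geometrically and introduce $\Cat$. Statements (1), (2) and (3) are proved in \S\ref{section:R}, \S\ref{section:canonical} and \S\ref{section:cluster}, respectively.

\section{$W$-algebras and the Miura product}\label{section:product}
\subsection{Some notation}
Fix coprime positive integers $p,q$ and put
\begin{align*}
 \kappa=-p/q,\qquad \ep=p+q.
\end{align*}
Let $H$ be the Heisenberg vertex algebra generated by a field with $h(z)h(w)\sim -pq/(z-w)^2$. Let $\W_n\subset H^{\otimes n}$ be the vertex subalgebra generated by the coefficients of
\begin{align}\label{eq:Miura}
 (\ep\partial_z+h_1(z))\cdots(\ep\partial_z+h_n(z))=\sum_{j=0}^n W^{(j)}(z)(\ep\partial_z)^{n-j},
\end{align}
and set $\W_0=\C$. Up to a scalar, the substitution $h_i=-qe_i$ turns \eqref{eq:Miura} into the usual Miura operator $\prod_i((\kappa-1)\partial_z+e_i(z))$. By \cite{FatLuk88,AraMol17}, $\W_n$ is freely generated by $W^{(1)},\dots,W^{(n)}$. It is the tensor product of the principal $W$-algebra $\W^{\kappa-n}(\mathfrak{sl}_n)$ and the Heisenberg algebra generated by $W^{(1)}$. Its conformal vector has the form
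\begin{align}\label{eq:omega}
 -\frac{1}{2pq}\sum_i h_i^2+\gamma\sum_i\Bigl(\frac{n+1}{2}-i\Bigr)\partial h_i
\end{align}
with $\gamma$ independent of $n$. Cutting the product \eqref{eq:Miura} in two shows that $\W_{m+n}\subset\W_m\otimes\W_n$.

We call a $\W_n$-module $M$ \emph{graded} if the zero mode of $W^{(1)}$ acts by a scalar and $M=\bigoplus_{d\geq0}M_d$, where $\dim M_d<\infty$ and $L_0$ acts on $M_d$ as $d$ plus a fixed scalar.

\subsection{The product}
Put $\theta=\ep z\partial_z$. For a $\W_n$-module $M$ consider the differential operator
\begin{align*}
 \D_M(\theta)=\Bigl(\sum_{j}W^{(j)}(z)(\ep\partial_z)^{n-j}\Bigr)\circ z^n=\theta^n+\sum_{j=1}^nU^{(j)}(z)\theta^{n-j},
\end{align*}
whose coefficients are fields on $M$. The field $U^{(j)}(z)$ is $z^jW^{(j)}(z)$ plus a constant linear combination of the $z^iW^{(i)}(z)$ with $i<j$. Hence a subspace is a submodule if and only if it is stable under the modes of $\D_M$, that is, of the $U^{(j)}$. Homomorphisms are characterized in the same way.

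For a scalar $t$, the shift $W^{(1)}(z)\mapsto W^{(1)}(z)+nt/z$ on the Heisenberg factor defines a new module $M^{[t]}$ on the same space. It satisfies $\D_{M^{[t]}}(\theta)=\D_M(\theta+t)$. Note that $\theta\mapsto\theta+t$ is conjugation by $z^{-t/\ep}$, so it respects products.

For a $\W_m$-module $M$ and a $\W_n$-module $N$, let $M\times N$ be the restriction of $M\otimes N^{[-\ep m]}$ to $\W_{m+n}$. The shift is chosen so that
\begin{align}\label{eq:product}
 \D_{M\times N}=\D_M\D_N\quad\text{on }M\otimes N.
\end{align}
The product is therefore associative and exact in each argument, and $(M\times N)^{[t]}=M^{[t]}\times N^{[t]}$. By \eqref{eq:omega}, shifts and products of graded modules are graded.

\subsection{Highest weight modules}
Let $\ba=\{a_1,\dots,a_n\}$ be a multiset of complex numbers. A vector has \emph{highest weight} $\ba$ if it is killed by all modes that lower the degree and the degree zero part of $\D(\theta)$ acts on it as $\prod_i(\theta+a_i)$. The Zhu algebra of $\W_n$ is the polynomial ring in the zero modes of the $U^{(j)}$. So the simple graded modules are the simple quotients $L(\ba)$ of the Verma modules $M(\ba)$, and $M(\ba)$ has graded dimension $\prod_{m\geq1}(1-s^m)^{-n}$, see \cite{Ara07}.

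Let $F(a)=L(\{a\})$ be the Fock module over $H=\W_1$ on which $h_0=a-\ep$, and put
\begin{align*}
 F(\ba)=F(a_1)\times\dots\times F(a_n).
\end{align*}
This is the Fock module over $H^{\otimes n}$ with zero modes $a_i-\ep i$. By \eqref{eq:product} its top vector has highest weight $\ba$. The eigenvalue of $L_0$ on it is symmetric in the $a_i$, so by \eqref{eq:omega} it equals
\begin{align}\label{eq:L0}
 -\frac{1}{2pq}\sum_i a_i^2+\Bigl(\text{a function of $n$ and }\sum_i a_i\Bigr).
\end{align}

Write $M_\lambda$ and $L_\lambda$ for the Verma and simple modules over $\widehat{\mathfrak{sl}}_n$ of level $\kappa-n$, and $\bar\lambda$ for the classical part of $\lambda$.

\begin{Th}[{\cite[Main Theorem 1 and \S7]{Ara07}}]\label{Th:reduction}
The ``$-$'' reduction is an exact functor from the category $\OO$ of $\widehat{\mathfrak{sl}}_n$ at level $\kappa-n$ to $\W^{\kappa-n}(\mathfrak{sl}_n)$-modules. Suppose that $\bar\lambda+\bar\rho$ is the projection of $(a_1/q,\dots,a_n/q)$. Up to the Heisenberg tensor factor, the functor sends $M_\lambda$ to $M(\ba)$. It sends $L_\lambda$ to $L(\ba)$ if $\langle\bar\lambda+\bar\rho,\alpha^\vee\rangle\notin\Z_{>0}$ for all positive roots $\alpha$ of $\mathfrak{sl}_n$, and to zero otherwise.
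\end{Th}

To match our labels with those of \cite{Ara07} we have used that a Fock module on which the $e_i$ have zero modes $\mu$ has highest weight $\gamma_{\mu-\kappa\bar\rho}$ \cite{FKW92,ACL19}. For $F(\ba)$ the weight $\mu-\kappa\bar\rho+\bar\rho$ is the projection of $-(a_i/q)_i$, and the reduction of $M_\lambda$ has highest weight $\gamma_{-w_0\bar\lambda}$. A global change $\ba\mapsto-\ba$ in this dictionary would not affect Theorem \ref{Th:multiplicity} below, since it amounts to dualizing vector bundles.

\begin{Lem}\label{Lem:Fock}
If $M(\ba)$ has finite length, then so does $F(\ba)$, and the two modules have the same composition factors.
\end{Lem}
\begin{proof}
Let $U_0$ be the algebra spanned by the words of total degree zero in the modes of elements of $\W_n$. The nonzero spaces $L(\bb)_d$ are simple and pairwise non-isomorphic $U_0$-modules. Hence the multiplicities of all $L(\bb)$ in a graded module $M$ are determined by the traces of $U_0$ on the spaces $M_d$. If the sum of these multiplicities is finite, it is the length of $M$.

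The traces on $M(\ba)_d$ and on $F(\ba)_d$ are polynomials in $a_1,\dots,a_n$. If no difference $a_i-a_j$, $i\ne j$, is an integer, then $M_\lambda$ is simple, and so is $M(\ba)$ by Theorem \ref{Th:reduction}. The canonical map $M(\ba)\to F(\ba)$ is then an isomorphism, as the graded dimensions agree. So the traces agree for all $\ba$.
\end{proof}

\section{Multiplicities and bundles on a weighted projective line}\label{section:bundles}
\subsection{The multiplicity formula}
Grade $\C[\xi,\eta]$ by $\deg\xi=p$, $\deg\eta=q$, and let
\begin{align*}
 X=\mathbb{P}(p,q)=[(\mathbb{A}^2\setminus 0)/\mathbb{G}_m].
\end{align*}
Its canonical bundle is $\OO(-\ep)$. Every vector bundle on $X$ is isomorphic to $\OO(\ba)=\bigoplus_i\OO(a_i)$ for a unique multiset $\ba$ of integers \cite{GeiLen87}. Let $\Bun$ be the stack of vector bundles on $X$, and let $\IC_{\bb}$ be the intersection complex of the closure of the point $\OO(\bb)$.

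\begin{Th}\label{Th:multiplicity}
Let $\ba$ be a multiset of integers. Then $M(\ba)$ has finite length, its composition factors $L(\bb)$ have integral $\bb$, and $[M(\ba):L(\bb)]$ is the total dimension of the stalk of $\IC_{\bb}$ at $\OO(\ba)$. All stalks of $\IC_\bb$ lie in degrees of a single parity.
\end{Th}

This is a reformulation of known results, but we need to carry out the matching precisely.

\begin{proof}
The case $n=1$ is trivial, so let $n\geq 2$.

\emph{The integral Weyl group.} Write $a_i=pu_i+qv_i$ with $0\leq u_i<q$, and order the entries so that $u_1\geq\dots\geq u_n$. Extend $u$ and $v$ to all $i\in\Z$ by
\begin{align*}
 u_{i+n}=u_i-q,\qquad v_{i+n}=v_i+p.
\end{align*}
Then $u$ is weakly decreasing. Let $\lambda$ be as in Theorem \ref{Th:reduction}. The value of $\lambda+\rho$ on the coroot of $\epsilon_i-\epsilon_j+m\delta$ is $(a_i-a_j-mp)/q$. This is an integer if and only if $m=u_i-u_j+qs$ with $s\in\Z$. In that case it equals $v_i-v_{j+sn}$, and the root is positive if and only if $i<j+sn$. The corresponding reflection keeps $u$ and exchanges $v_i$ with $v_{j+sn}$.

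Hence the integral Weyl group of $\lambda$ is, as a Coxeter group, the affine symmetric group $\widehat S_n$, acting by $(yv)_i=v_{y^{-1}(i)}$. The anti-dominant weight $\lambda^\circ$ of the orbit corresponds to the weakly increasing rearrangement $v^\circ$ of $v$. The stabilizers $S_u$ of $u$ and $S_v$ of $v^\circ$ are finite standard parabolic subgroups. The integral roots with $m=0$ are the roots of $S_u$. Put
\begin{align*}
 \ba(y)=\{pu_i+q(yv^\circ)_i;\ 1\leq i\leq n\}.
\end{align*}
Then $\ba(y)=\ba(y')$ if and only if $y'\in S_uyS_v$.

\emph{The multiplicities.} For $w\in\widehat S_n$ set
\begin{align*}
 c_w=\sum_{y\leq w}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\ch M_{y\circ\lambda^\circ},
\end{align*}
where the $P_{y,w}$ are the Kazhdan--Lusztig polynomials. If $w$ is shortest in $wS_v$, then $c_w=\ch L_{w\circ\lambda^\circ}$ by \cite[Theorem 1.1]{KasTan00}. Otherwise $c_w=0$, because $P_{y,w}=P_{ys,w}$ whenever $ws<w$. Inverting gives
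\begin{align*}
 \ch M_{y\circ\lambda^\circ}=\sum_{w\leq y}Q_{w,y}(1)c_w,
\end{align*}
where the $Q_{w,y}$ are the inverse Kazhdan--Lusztig polynomials.

Let $w$ be shortest in $wS_v$. By Theorem \ref{Th:reduction}, the reduction of $L_{w\circ\lambda^\circ}$ is nonzero if and only if $(wv^\circ)_i\leq(wv^\circ)_{i+1}$ for all $s_i\in S_u$. This inequality holds if $s_iw>w$. If $s_iw<w$ the opposite inequality holds, and it is strict since $s_iw\notin wS_v$. So the reduction is nonzero exactly when $w$ is shortest in $S_uwS_v$. Thus $M(\ba(y))$ has finite length, its composition factors are among the $L(\ba(w))$ for such $w$, and
\begin{align}\label{eq:Q}
 [M(\ba(y)):L(\ba(w))]=Q_{w,y}(1).
\end{align}

\emph{The geometry.} Vector bundles on $X$ are the same as vector bundles on $\mathbb{P}^1$ with parabolic structures at $0$ and $\infty$. Explicitly, put $\zeta=\xi^q/\eta^p$. A bundle amounts to a free $\C[\zeta^{\pm1}]$-module with two decreasing chains of lattices: a chain $\mathcal F^r$ at $0$ with $\zeta \mathcal F^r=\mathcal F^{r+q}$, and a chain $\mathcal G^s$ at $\infty$ with $\zeta^{-1}\mathcal G^s=\mathcal G^{s+p}$. For $\OO(a)$ the module is the degree $a$ part of $\C[\xi^{\pm1},\eta^{\pm1}]$, filtered by the exponents of $\xi$ and of $\eta$. So $\OO(\ba(y))$ is given by a space with basis $(f_i)_{i\in\Z}$, where $\zeta f_{i+n}=f_i$, and the chains
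\begin{align*}
 \mathcal F^r=\langle f_i;\ u_i\geq r\rangle,\qquad \mathcal G^s=\langle f_{y(i)};\ v^\circ_i\geq s\rangle.
\end{align*}

Consider the component of $\Bun$ containing $\OO(\ba)$. Let $\mathcal B$ be the stack of its bundles together with refinements of both chains to complete ones. The forgetful map $\pi$ is smooth and surjective with connected fibers. Up to scalar automorphisms, $\mathcal B$ is the quotient of the thick affine flag variety by the Iwahori subgroup. Its points are indexed by $y\in\widehat S_n$. The point $y$ has codimension $\ell(y)$ and is given by the chains $\langle f_i;\ i\leq r\rangle$ and $\langle f_{y(i)};\ i\geq s\rangle$. Since $u$ decreases and $v^\circ$ increases, $\pi(y)=\OO(\ba(y))$.

The preimage of $\OO(\ba(w))$ is therefore $S_uwS_v$, and its shortest element $w$ is dense in it. Hence $\pi^*\IC_{\ba(w)}$ is a shift of the intersection complex of the closure of $w$. By \cite{KasTan90} the stalks of the latter lie in degrees of one parity, and the stalk at $y$ has Poincar\'e polynomial $Q_{w,y}$. Comparison with \eqref{eq:Q} finishes the proof.
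\end{proof}

\subsection{The monoidal category $\Cat$}
Let $\Cat_n$ be the category of $\W_n$-modules of finite length whose composition factors are $L(\ba)$ with integral $\ba$, and let $\Cat=\bigoplus_{n\geq 0}\Cat_n$. For an interval $J\subset\Z$ let $\Cat_J\subset\Cat$ be the Serre subcategory generated by the $L(\ba)$ with all $a_i\in J$. Put $x_a=[F(a)]$.

\begin{Pro}\label{Pro:ring}
The categories $\Cat$ and $\Cat_J$ are closed under $\times$. The Grothendieck ring $K(\Cat_J)$ is the polynomial ring $\Z[x_a;\ a\in J]$, and $[M(\ba)]=x_{a_1}\cdots x_{a_n}$.
\end{Pro}
\begin{proof}
By Serre duality, all $a_i$ are nonnegative if and only if
\begin{align}\label{eq:open}
 H^1(X,\OO(\ba)\otimes\OO(-i))=0\quad\text{for }0\leq i<\ep.
\end{align}
This is an open condition. Twisting and dualizing, we see that ``$a_i\in J$ for all $i$'' is an open condition as well. For such $\ba$, Theorem \ref{Th:multiplicity} and Lemma \ref{Lem:Fock} show that $M(\ba)$ and $F(\ba)$ belong to $\Cat_J$ and have the same class. The product $L(\ba)\times L(\bb)$ is a subquotient of $F(\ba)\times F(\bb)$, which is again a Fock module, so $\Cat_J$ is closed under $\times$. Finally, the classes $[M(\ba)]$ are unitriangular with respect to the simple classes, so they form a basis.
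\end{proof}

The shift $M\mapsto M^{[1]}$ is a monoidal autoequivalence of $\Cat$. Any finite set of objects can thus be moved into some $\Cat_{[0,r]}$.

\section{$R$-matrices, heads and socles}\label{section:R}
\subsection{Submodules of products}
\begin{Lem}\label{Lem:monic}
Let $Y\subset M\times N$ be a submodule. The smallest subspace $M'\subset M$ with $Y\subset M'\otimes N$ is a submodule of $M$. Likewise, the smallest subspace $N'\subset N$ with $Y\subset M\otimes N'$ is a submodule of $N$.
\end{Lem}
\begin{proof}
Write $y\in Y$ as $\sum_i m_i\otimes n_i$ with linearly independent $n_i$. The vectors $m_i$ obtained in this way span $M'$. Let $\pi:M\to M/M'$ be the projection and put $E_i=\pi\D_Mm_i$. This is a differential operator with coefficients in $(M/M')((z))$. Since $Y$ is a submodule, \eqref{eq:product} gives
\begin{align*}
 \sum_iE_i\circ(\D_Nn_i)=0.
\end{align*}
Suppose that some $E_i$ is nonzero. Let $j$ be the largest order that occurs, and let $E_{ij}$ be the coefficient of $\theta^j$ in $E_i$. As $\D_N$ is monic, the leading coefficient of the sum is $\sum_iE_{ij}\otimes n_i\neq0$, a contradiction. So all $E_i$ vanish, which means that $M'$ is stable under $\D_M$. The second assertion follows in the same way from the fact that $\D_M$ is monic.
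\end{proof}

\begin{Lem}\label{Lem:triple}
Let $N$ be simple, and let $X\subset M_1\times N$ and $Y\subset N\times M_2$ be submodules.
\begin{enumerate}
\item If $M_1\times Y\subset X\times M_2$, then $Y=0$ or $X=M_1\times N$.
\item If $X\times M_2\subset M_1\times Y$, then $X=0$ or $Y=N\times M_2$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $Y\neq0$. By Lemma \ref{Lem:monic}, the contractions of elements of $Y$ with linear forms on $M_2$ span $N$. Contracting the given inclusion with these forms yields $M_1\otimes N\subset X$. The proof of (2) is symmetric.
\end{proof}

\subsection{Degeneration at infinity}
Let $K=\C(t)$, and let $K_0$ and $K_\infty$ be its local rings at $t=0$ and $t=\infty$. Put $M_t=(M\otimes K)^{[t]}$. Products involving $M_t$, and homomorphisms between them, are taken over $K$.

\begin{Pro}\label{Pro:generic}
Let $M$ be a simple graded $\W_m$-module.
\begin{enumerate}
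\item For a simple graded $\W_n$-module $N$, the modules $M_t\times N$ and $N\times M_t$ are simple and isomorphic. The isomorphism is unique up to $K^\times$.
\item For graded $\W_n$-modules $Z',Z$ of finite length, the spaces
\begin{align*}
 \Hom(M_t\times Z',Z\times M_t)\quad\text{and}\quad\Hom(Z'\times M_t,M_t\times Z)
\end{align*}
have dimension at most $\dim_\C\Hom(Z',Z)$ over $K$.
\end{enumerate}
\end{Pro}
\begin{proof}
Let $\D$ be the operator of $M_t\times Z$. Then
\begin{align*}
 t^{-m}\D(\theta)&=t^{-m}\D_M(\theta+t)\D_Z(\theta)=\D_Z(\theta)+O(t^{-1}),\\
 (-t)^{-n}\D(\theta-t)&=(-t)^{-n}\D_M(\theta)\D_Z(\theta-t)=\D_M(\theta)+O(t^{-1}).
\end{align*}
The same two limits are obtained for $Z\times M_t$. Let $\mathcal E$ be the set of modes of the operators on the left. They are $K$-linear combinations of modes of $\W_{m+n}$, and they preserve the lattice $M\otimes Z\otimes K_\infty$. Modulo $t^{-1}$ they give the separate actions of $\W_m$ and $\W_n$ on $M\otimes Z$.

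(1) A nonzero submodule of $M_t\times N$ is graded. Intersect it with the lattice and reduce modulo $t^{-1}$. The result is a $\W_m\otimes\W_n$-submodule of $M\otimes N$ with the same graded dimension, so it is all of $M\otimes N$. Thus $M_t\times N$ is simple, and so is $N\times M_t$. By \eqref{eq:product} their one-dimensional top spaces have the same highest weight, and (1) follows.

(2) We treat the first space; the second is similar. The $\W_m\otimes\W_n$-module $M\otimes Z'$ is generated by finitely many homogeneous vectors. By Nakayama's lemma in each degree, these vectors generate $M\otimes Z'\otimes K_\infty$ under $\mathcal E$ and $K_\infty$. Hence a homomorphism is determined by its values on them, and it preserves the lattices as soon as these values lie in the lattice.

Take a subspace of homomorphisms of dimension $d<\infty$. Its lattice-preserving elements form a free $K_\infty$-module of rank $d$. Reduction modulo $t^{-1}$ maps a basis of this module to $d$ linearly independent elements of
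\begin{align*}
 \Hom_{\W_m\otimes\W_n}(M\otimes Z',M\otimes Z)=\Hom(Z',Z).
\end{align*}
This gives the bound.
\end{proof}

\subsection{Renormalized $R$-matrices}
Let $M,N\in\Cat$ be simple. By Proposition \ref{Pro:ring}, $M\times N$ is finitely generated. By Nakayama's lemma, so is the lattice $M\otimes N\otimes K_0\subset M_t\times N$. We can therefore normalize the isomorphism
\begin{align*}
 R_{M,N}:M_t\times N\to N\times M_t
\end{align*}
so that it is regular at $t=0$ in all degrees and has a nonzero value
\begin{align*}
 r_{M,N}:M\times N\to N\times M.
\end{align*}
This homomorphism is well defined up to a scalar. Shifting by $[-t]$ shows that normalizing $R_{M,N}^{-1}$ in the same way produces $r_{N,M}$.

\begin{Th}\label{Th:head}
Let $M,N\in\Cat$ be simple, and suppose that one of them is real. Then $\ker r_{M,N}$ is the unique maximal submodule of $M\times N$, and $\im r_{M,N}$ is the unique simple submodule of $N\times M$. In particular both products have simple heads and simple socles, and the head of each is isomorphic to the socle of the other.
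\end{Th}
\begin{proof}
Assume first that $M$ is real, and write $r=r_{M,N}$. Since $M\times M$ is simple we may take $r_{M,M}=\mathrm{id}$.

\emph{The socle.} Put $Z=N\times M$ and
\begin{align*}
 \varrho=(N\times R_{M,M})\circ(R_{M,N}\times M):M_t\times Z\to Z\times M_t.
\end{align*}
Its value at $t=0$ is $r\times M$. Let $S\subset Z$ be a simple submodule and $V=\Hom(S,Z)$. By Proposition \ref{Pro:generic} (2), the maps $(\psi\times M_t)\circ R_{M,S}$ with $\psi\in V\otimes K$ exhaust the homomorphisms $M_t\times S\to Z\times M_t$. So there is a linear map $\sigma:V\to V\otimes K$ with
\begin{align}\label{eq:sigma}
 \varrho\circ(M_t\times\varphi)=(\sigma(\varphi)\times M_t)\circ R_{M,S}\quad\text{for }\varphi\in V.
\end{align}

Let $\varphi\neq0$. The left side of \eqref{eq:sigma} is regular at $t=0$. Its value is nonzero, for otherwise $M\times\varphi(S)\subset(\ker r)\times M$, against Lemma \ref{Lem:triple} (1). Every nonzero element of $V$ is injective and $r_{M,S}\ne0$, so the right side has the same order at $t=0$ as $\sigma(\varphi)$. Hence $\sigma(\varphi)$ is regular, with a nonzero value $\sigma_0(\varphi)$. Thus $\sigma_0$ is a linear automorphism of the finite-dimensional space $V$.

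Choose $\varphi$ so that $\sigma_0(\varphi)$ is the inclusion $S\subset Z$. At $t=0$, \eqref{eq:sigma} gives
\begin{align*}
 M\times\varphi(S)\subset r^{-1}(S)\times M.
\end{align*}
By Lemma \ref{Lem:triple} (1) we get $r^{-1}(S)=M\times N$, and so $\im r=S$.

\emph{The head.} Now put $Z=M\times N$ and $\varrho=(M\times R_{M,N})\circ(R_{M,M}\times N)$. The value of $\varrho$ at $t=0$ is $M\times r$. Let $\psi:Z\to S$ be a simple quotient and $V=\Hom(Z,S)$. As before, there is a linear map $\sigma:V\to V\otimes K$ with
\begin{align*}
 (\varphi\times M_t)\circ\varrho=R_{M,S}\circ(M_t\times\sigma(\varphi))\quad\text{for }\varphi\in V.
\end{align*}
For $\varphi\neq0$ the left side is nonzero at $t=0$, since Lemma \ref{Lem:triple} (1) excludes the inclusion $M\times\im r\subset(\ker\varphi)\times M$. The nonzero elements of $V$ are surjective, so again $\sigma$ specializes to an automorphism $\sigma_0$ of $V$. Choose $\varphi$ with $\sigma_0(\varphi)=\psi$. Then
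\begin{align*}
 M\times r(\ker\psi)\subset(\ker\varphi)\times M.
\end{align*}
Lemma \ref{Lem:triple} (1) gives $r(\ker\psi)=0$, so $\ker\psi=\ker r$.

If $N$ is the real module, reverse the order of the factors throughout. The argument then uses the normalized inverse $R$-matrices, Lemma \ref{Lem:triple} (2), and the second space in Proposition \ref{Pro:generic} (2).
\end{proof}

\begin{Co}
Let $M_0,\dots,M_l\in\Cat$ be simple, with $M_1,\dots,M_l$ real. Then $M_0\times\dots\times M_l$ is simple if and only if $M_i\times M_j$ is simple for all $i<j$.
\end{Co}
\begin{proof}
Since $K(\Cat)$ is commutative, the order of the factors is irrelevant, and the condition is necessary by exactness. Conversely, by induction $N=M_0\times\dots\times M_{l-1}$ is simple. The maps $r_{M_l,M_i}$ are nonzero maps between simple modules, hence isomorphisms. By Proposition \ref{Pro:generic} (1), $R_{M_l,N}$ is proportional to the composite of the $R_{M_l,M_i}$. So $r_{M_l,N}$ is an isomorphism, and its image $N\times M_l$ is simple by Theorem \ref{Th:head}.
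\end{proof}

\section{Simple modules and the dual canonical basis}\label{section:canonical}
\subsection{An affine quiver}
Let $\Gamma$ be the quiver with vertices $0,1,\dots,\ep-1$, with an arrow $i\to i-p$ for each $i\geq p$ and an arrow $i\to i-q$ for each $i\geq q$. It has no oriented cycles, and its underlying graph is of type $A^{(1)}_{\ep-1}$. Let $\n$ be the positive part of the corresponding Kac--Moody algebra, with Chevalley generators $e_i$. The indices of the simple roots $\alpha_i$ and the simple reflections $s_i$ are now read modulo $\ep$.

The bundle $T=\bigoplus_{i=0}^{\ep-1}\OO(i)$ is a tilting bundle on $X$, see \cite{GeiLen87} and \cite[\S2]{AKO08}. Its endomorphism algebra is the path algebra of $\Gamma$, the arrows being $\xi$ and $\eta$; there are no relations because $\deg\xi\eta=\ep$. Thus $\mathrm{RHom}(T,-)$ is a derived equivalence between coherent sheaves on $X$ and representations of $\Gamma$. Put
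\begin{align*}
 \Pi_a=\Hom(T,\OO(a))\quad(a\geq0),\qquad \Pi_\ba=\bigoplus_i\Pi_{a_i}.
\end{align*}
The representations $\Pi_0,\dots,\Pi_{\ep-1}$ are the indecomposable projectives, and the inverse Auslander--Reiten translation takes $\Pi_a$ to $\Pi_{a+\ep}$. So the $\Pi_a$ are all the indecomposable preprojective representations. We have
\begin{align}\label{eq:directed}
 \Hom(\Pi_b,\Pi_a)=0\ \text{ for }a<b,\qquad \Ext^1(\Pi_a,\Pi_b)=0\ \text{ for }a\leq b.
\end{align}
By the theory of reflection functors \cite{BGP73}, the dimension vector of $\Pi_a$ is $\beta_a=s_0s_1\cdots s_{a-1}(\alpha_a)$. The expression
\begin{align*}
 w_r=s_0s_1\cdots s_r
\end{align*}
is reduced, with inversions $\beta_0,\dots,\beta_r$.

Let $E_d$ be the space of representations of dimension vector $d$, with its group $G_d$. The derived equivalence commutes with base change. So it identifies the open substack \eqref{eq:open} of $\Bun$ with the open substack of $\bigsqcup_d[E_d/G_d]$ formed by the preprojective representations. For $\bb$ with nonnegative entries let $B_\bb$ be the intersection complex of the orbit closure of $\Pi_\bb$. By Theorem \ref{Th:multiplicity}, the Euler characteristics of its stalks are
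\begin{align}\label{eq:stalk}
 \chi\bigl((B_\bb)_{\Pi_\ba}\bigr)=\pm[M(\ba):L(\bb)],
\end{align}
with a sign depending only on $\bb$.

\subsection{The canonical basis}
Let $\bi=(i_1,\dots,i_m)$ be a word in the vertices, of weight $d$. For $Y\in E_d$ let $\Fl_\bi(Y)$ be the variety of chains of subrepresentations $Y=Y^0\supset\dots\supset Y^m=0$ in which $Y^{l-1}/Y^l$ is the simple representation at $i_l$. These varieties are the fibers of a proper map $\pi_\bi$ from a smooth irreducible variety to $E_d$. Put $\mathcal K_\bi=(\pi_\bi)_*\C$. Let $\B$ be the set of simple perverse sheaves that occur, up to shift, in some $\mathcal K_\bi$.

Let $\A$ be the graded dual of $U(\n)$. It is a commutative algebra. We use the following facts.
\begin{enumerate}
\item[(a)] The set $\B$ is a basis of $U(\n)$, the canonical basis at $v=1$, in such a way that $e_{i_1}\cdots e_{i_m}=\sum_{B}m_{\bi,B}B$. Here $m_{\bi,B}$ is the total multiplicity of the shifts of $B$ in $\mathcal K_\bi$ \cite{Lus91,Lus93}.
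\item[(b)] The dual basis $\B^*=\{B^*\}$ of $\A$ has nonnegative structure constants \cite{Lus91,Lus93}.
\item[(c)] The equivariant groups $\Ext^l_{G_d}(\mathcal K_\bi,\mathcal K_\bj)$ vanish for odd $l$ \cite{VarVas11}.
\end{enumerate}
The next lemma introduces evaluation forms of the kind used in \cite{GLS11}.

\begin{Lem}\label{Lem:delta}
For every representation $Y$ there is $\delta_Y\in\A$ with
$\delta_Y(e_{i_1}\cdots e_{i_m})=\chi(\Fl_\bi(Y))$.
We have $\delta_{Y\oplus Y'}=\delta_Y\delta_{Y'}$. Moreover $\delta_Y(B)=\pm\chi(B_Y)$ for $B\in\B$, with a sign depending only on $B$.
\end{Lem}
\begin{proof}
If $B[l]$ is a summand of $\mathcal K_\bi$ and $B[l']$ is a summand of $\mathcal K_\bj$, then $l\equiv l'$ modulo $2$ by (c). So the sign $\tau_B=(-1)^l$ is well defined, and
\begin{align*}
 \chi(\Fl_\bi(Y))=\sum_Bm_{\bi,B}\,\tau_B\,\chi(B_Y).
\end{align*}
By (a), the form given by $\delta_Y(B)=\tau_B\chi(B_Y)$ has the required values on monomials.

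Let $\mathbb G_m$ act on $Y\oplus Y'$ by scaling $Y'$. Its fixed locus in $\Fl_\bi(Y\oplus Y')$ is the disjoint union of the varieties $\Fl_{\bj}(Y)\times\Fl_{\bj'}(Y')$, over all ways of splitting $\bi$ into two subwords $\bj,\bj'$. Taking Euler characteristics gives $\delta_{Y\oplus Y'}=\delta_Y\delta_{Y'}$.
\end{proof}

\begin{Lem}\label{Lem:support}
The elements of $\B$ with a nonzero stalk at some preprojective representation are exactly the $B_\bb$.
\end{Lem}
\begin{proof}
The preprojective locus of $E_d$ is open and consists of finitely many orbits, with connected stabilizers. So an equivariant simple perverse sheaf that is nonzero on it is some $B_\bb$.

For the converse we argue as in \cite{Rei03}. Write $\Pi_\bb=\bigoplus_a\Pi_a^{\oplus m_a}$. Let $\bi_a$ be the weakly decreasing word of weight $m_a\beta_a$, and let $\bi=\bi_0\bi_1\cdots$. All arrows of $\Gamma$ lower the vertex, so every representation of dimension vector $m_a\beta_a$ has a chain of type $\bi_a$. By \eqref{eq:directed}, the orbit of $\Pi_a^{\oplus m_a}$ is open. Hence, on a dense open subset of the source of $\pi_\bi$, the subquotient belonging to $\bi_a$ is $\Pi_a^{\oplus m_a}$ for every $a$. This filtration splits, again by \eqref{eq:directed}. So the support of $\mathcal K_\bi$ is the orbit closure of $\Pi_\bb$, and a shift of $B_\bb$ is a summand of $\mathcal K_\bi$.
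\end{proof}

\subsection{The Grothendieck ring}
Let $\n'_r\subset\n$ be the sum of the root spaces $\n_\alpha$ with $\alpha\notin\{\beta_0,\dots,\beta_r\}$. It is a subalgebra. The coordinate ring of the unipotent subgroup attached to $w_r$ is the subalgebra
\begin{align*}
 \A(w_r)=\{f\in\A;\ f(U(\n)\n_r')=0\},
\end{align*}
see \cite[\S8]{GLS11}. By the PBW theorem it has the graded dimension of a polynomial ring with generators of weights $\beta_0,\dots,\beta_r$.

\begin{Th}\label{Th:canonical}
For every $r\geq0$, the assignment $x_a\mapsto\delta_{\Pi_a}$ defines an algebra isomorphism
\begin{align*}
 \Phi:K(\Cat_{[0,r]})\otimes\C\xrightarrow{\ \sim\ }\A(w_r),\qquad\text{and}\qquad\Phi([L(\bb)])=B_\bb^*.
\end{align*}
In particular the simple modules correspond bijectively to $\B^*\cap\A(w_r)$, and the multiplicity $[L(\ba)\times L(\bb):L(\mathbf c)]$ is the coefficient of $B^*_{\mathbf c}$ in $B^*_\ba B^*_\bb$.
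\end{Th}
\begin{proof}
By Proposition \ref{Pro:ring} and Lemma \ref{Lem:delta}, $\Phi$ is a homomorphism to $\A$ with $\Phi([M(\ba)])=\delta_{\Pi_\ba}$. Lemmas \ref{Lem:delta} and \ref{Lem:support}, together with \eqref{eq:stalk}, give
\begin{align}\label{eq:expansion}
 \delta_{\Pi_\ba}=\sum_\bb[M(\ba):L(\bb)]\,\nu_\bb B^*_\bb
\end{align}
with signs $\nu_\bb$ independent of $\ba$. Hence $\Phi([L(\bb)])=\nu_\bb B_\bb^*$, and $\Phi$ is injective.

We now determine the signs. For $\ba=\{a\}$ the sum \eqref{eq:expansion} has a single term. Evaluate it on the monomial of the weakly decreasing word $\bi$ of weight $\beta_a$. The variety $\Fl_\bi(\Pi_a)$ is a product of full flag varieties, so the left side is positive. By (a) this forces $\nu_{\{a\}}=1$. Then every $\delta_{\Pi_\ba}$ is a product of elements of $\B^*$, and has nonnegative coefficients by (b). Its coefficient at $B_\ba^*$ is $\nu_\ba$, so $\nu_\ba=1$.

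It remains to find the image. Let $a\leq r$ and $e\in\n_\alpha\subset\n'_r$. By Fubini's theorem for the Euler characteristic,
\begin{align*}
 \delta_{\Pi_a}(e_{i_1}\cdots e_{i_m}e)=\int\delta_{Y^m}(e)\,d\chi,
\end{align*}
where the integral is over the chains $\Pi_a=Y^0\supset\dots\supset Y^m$ with successive simple quotients at $i_1,\dots,i_m$. Since $e$ is primitive and $\delta$ is multiplicative, $\delta_{Y^m}(e)$ vanishes unless $Y^m$ is indecomposable of dimension vector $\alpha$. But an indecomposable subrepresentation of $\Pi_a$ is preprojective, so by \eqref{eq:directed} it is $\Pi_b$ with $b\leq a$. As $\alpha\neq\beta_b$, the integral is zero. Thus $\delta_{\Pi_a}\in\A(w_r)$. So $\Phi$ maps into $\A(w_r)$, and it is onto because the graded dimensions agree.
\end{proof}

\section{Monoidal categorification}\label{section:cluster}
\subsection{Cluster monomials}
We recall two results on $\A(w_r)$. The conventions of the papers cited may differ from ours by the anti-automorphism of $U(\n)$ fixing the $e_i$. This is harmless, since it preserves $\B$ and induces an algebra automorphism of $\A$.

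\begin{Th}[\cite{GLS11,GLS13}]\label{Th:GLS}
The algebra $\A(w_r)$ is a cluster algebra whose frozen variables are not inverted. Among its cluster variables, frozen ones included, are the unipotent minors $D_n(a)$ of weight $\beta_a+\beta_{a+\ep}+\dots+\beta_{a+(n-1)\ep}$, where $n\geq1$, $a\geq0$ and $a+(n-1)\ep\leq r$. Those with $a<\ep$ form the initial cluster, and the $D_1(a)$ are the dual PBW generators. With $D_0=1$, each identity
\begin{align}\label{eq:T}
 D_n(a)D_n(a+\ep)=D_{n+1}(a)D_{n-1}(a+\ep)+D_n(a+p)D_n(a+q),
\end{align}
where $a+n\ep\leq r$, holds and is an exchange relation.
\end{Th}

Formula \eqref{eq:T} is the determinantal identity of \cite[\S13]{GLS11} and \cite[\S5]{GLS13}, written out for our reduced word. The neighbors of the vertex $a$ are $a+p$ and $a+q$ modulo $\ep$.

\begin{Th}[\cite{KKKO18}, specialized at $v=1$]\label{Th:KKKO}
Every cluster monomial of $\A(w_r)$ belongs to $\B^*$.
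\end{Th}

\begin{Th}\label{Th:cluster}
The category $\Cat_{[0,r]}$ is a monoidal categorification of $\A(w_r)$, in the following sense.
\begin{enumerate}
\item Every cluster monomial equals $\Phi([L])$ for a unique simple module $L$, and $L$ is real.
\item Let $\Phi([L])\Phi([L'])=m_++m_-$ be an exchange relation. Then there are non-split exact sequences
\begin{align*}
 0\to S\to L\times L'\to S'\to0,\qquad 0\to S'\to L'\times L\to S\to0,
\end{align*}
where $S$ and $S'$ are the simple modules corresponding to $m_+$ and $m_-$, in some order.
\end{enumerate}
\end{Th}
\begin{proof}
(1) The module $L$ exists by Theorems \ref{Th:canonical} and \ref{Th:KKKO}. It is real because the square of a cluster monomial is a cluster monomial.

(2) Both $m_+$ and $m_-$ are cluster monomials. So the two products have length two, with the stated composition factors. Since $L$ is real, the assertion follows from Theorem \ref{Th:head}.
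\end{proof}

\subsection{The $T$-system for vacuum modules}\label{subsection:T}
For $a\in\Z$ put
\begin{align*}
 V_n(a)=L(\{a,a+\ep,\dots,a+(n-1)\ep\}),\qquad V_0(a)=\C.
\end{align*}

\begin{Th}\label{Th:T-system}
Let $n\geq1$ and $a\in\Z$.
\begin{enumerate}
\item The module $V_n(a)$ is real and isomorphic to the shifted vacuum module $\W_n^{[a-\ep]}$. Its class is $\det(x_{a+pi+qj})_{0\leq i,j<n}$, and $\Phi([V_n(a)])=D_n(a)$ for $a\geq0$.
\item There is a non-split exact sequence with simple outer terms
\begin{align*}
 0\to V_{n+1}(a)\times V_{n-1}(a+\ep)\to V_n(a)\times V_n(a+\ep)\to V_n(a+p)\times V_n(a+q)\to0.
\end{align*}
\end{enumerate}
\end{Th}
\begin{proof}
By shifting we may assume that $a\geq0$. Take $r$ large.

(1) By Theorem \ref{Th:canonical}, $\Phi(x_a)$ is the only element of $\B^*$ of weight $\beta_a$ that lies in $\A(w_a)$ and not in $\A(w_{a-1})$, where $\A(w_{-1})=\C$. The dual PBW generator $D_1(a)$ has these properties, so $D_1(a)=\Phi(x_a)$. By the Desnanot--Jacobi identity, the determinants in (1) satisfy the recursion \eqref{eq:T}. Since $\A(w_r)$ is a domain, induction on $n$ shows that $\Phi$ maps them to the $D_n(a)$. By Theorem \ref{Th:cluster}, the determinant is therefore the class of a real simple module $L(\bb)$.

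The class $[L(\bb)]$ is $[M(\bb)]$ plus a combination of Verma classes with larger lowest $L_0$-eigenvalue. By \eqref{eq:L0}, the term of the determinant indexed by a permutation $\sigma$ begins in degree $\sum_ii(i-\sigma(i))$ relative to the diagonal term. This number is positive for $\sigma\neq1$, so $L(\bb)=V_n(a)$. By the Weyl denominator formula, the graded dimension of $V_n(a)$ is
\begin{align*}
 \prod_{0\le i<j<n}(1-s^{j-i})\prod_{m\geq1}(1-s^m)^{-n}=\prod_{j=1}^n\prod_{m\geq j}(1-s^m)^{-1}.
\end{align*}
This is the graded dimension of $\W_n$. The vacuum vector has highest weight $\{\ep,2\ep,\dots,n\ep\}$, so $V_n(a)$ is a quotient of $\W_n^{[a-\ep]}$. Hence the two are isomorphic.

(2) Since \eqref{eq:T} is an exchange relation, Theorem \ref{Th:cluster} shows that the outer terms are simple and that the middle term is a non-split extension of one by the other. It remains to find a nonzero map from the left term to the middle one.

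Put $F=F(a+n\ep)$. By (1), the inclusions $\W_{l+1}\subset\W_l\otimes H$ give embeddings
\begin{align*}
 V_{n+1}(a)\hookrightarrow V_n(a)\times F,\qquad V_n(a+\ep)\hookrightarrow V_{n-1}(a+\ep)\times F,
\end{align*}
which preserve the top vectors. The module $F$ is real. So by Theorem \ref{Th:head} the second embedding yields a surjection $F\times V_{n-1}(a+\ep)\to V_n(a+\ep)$. It is nonzero on the top vector, because both modules have the same lowest $L_0$-eigenvalue. The composite
\begin{align*}
 V_{n+1}(a)\times V_{n-1}(a+\ep)\to V_n(a)\times F\times V_{n-1}(a+\ep)\to V_n(a)\times V_n(a+\ep)
\end{align*}
is then nonzero on the top vector, as required.
\end{proof}

\end{document}
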